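\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\title{Real Simple Modules Come from Rigid Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmIntro}{Theorem}
\theoremstyle{definition}
\newtheorem{exIntro}[thmIntro]{Example}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tB}{\widetilde B}
\newcommand{\dd}{\mathfrak d}
\newcommand{\hd}{\mathbin{\nabla}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Fac}{Fac}
\DeclareMathOperator{\dimv}{\underline{dim}}

\begin{document}
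\maketitle

\begin{abstract}
A dual canonical basis element is real if its square is again in the basis. We prove that every real element is the cluster character of a rigid module, for all Grassmannians and for all unipotent subgroups $N(w)$ of symmetric Kac--Moody groups. In type $A$ this shows that every $\square$-irreducible representation of a $p$-adic general linear group satisfies the open orbit condition, as conjectured by Lapid and M\'inguez. It also reduces the Hernandez--Leclerc conjecture on real simple modules to the reachability of rigid modules. The main step holds for every finite-dimensional Jacobian algebra, including those of positroids: no vertex of a Newton polytope can cancel in a linear combination of generic cluster characters.
\end{abstract}

\section{Introduction}

A consistent dimer model in a disk determines a positroid and a boundary algebra. The open positroid variety has a cluster structure~\cite{GL}, which is categorified by the Gorenstein-projective modules over the completed boundary algebra~\cite{Pre}. Berggren and Serhiyenko~\cite{BS} computed this algebra from the decorated permutation, as a step towards understanding its modules. In this paper we study how much of the multiplicative structure of the coordinate ring these modules detect.

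The model case is the uniform positroid. Here the cluster structure is Scott's~\cite{Scott}, and the boundary algebra is the circle algebra of Jensen--King--Su~\cite{JKS,BKM}. Its module category lifts one of the categories $\mathcal C_w$ of modules over a preprojective algebra, which categorify the rings $\C[N(w)]$ for all symmetric Kac--Moody groups~\cite{GLS11}. Each module $X$ has a cluster character $\varphi_X$, and the characters of generic modules form the dual semicanonical basis. Cluster monomials are the characters of those rigid modules which are \emph{reachable}, meaning obtained by mutation from the initial ones. Rigid modules of small rank over the circle algebra are studied in~\cite{BBE}.

The same rings have a second categorification, by modules over quiver Hecke algebras. The classes $b_L$ of the simple modules $L$ form the dual canonical basis. One calls $L$ \emph{real} if $L\circ L$ is simple, that is, if $b_L^2$ is again a basis element. Leclerc~\cite{Lec} discovered that this can fail. Hernandez and Leclerc~\cite{HL} conjectured that the real elements are exactly the cluster monomials. Cluster monomials are real by~\cite{KKKO,Qin17}, and Sakamoto~\cite{Sak} has proved the converse for acyclic cluster algebras. In type $A$, Lapid and M\'inguez~\cite{LM18}, following Gei\ss--Leclerc--Schr\"oer, conjectured that $L$ is real exactly when the corresponding generic module is rigid. They proved this for regular multisegments.

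The usual comparisons of the two categorifications proceed by mutation~\cite{Qin24,Cao,BFL,CFM}, so they say little about a real module which is not already known to be reachable. Our main result needs no such assumption.

\begin{thmIntro}[Theorem~\ref{thm:rigid}]\label{thm:A}
Let $b_L\in\C[N(w)]$ be the class of a real simple module. Then $b_L=\varphi_X$ for a rigid module $X\in\mathcal C_w$. In particular, $b_L$ belongs to the dual semicanonical basis.
\end{thmIntro}

Thus the Hernandez--Leclerc conjecture for $\C[N(w)]$ follows from the statement that rigid modules in $\mathcal C_w$ are reachable. We do not prove reachability here, nor the converse of Theorem~\ref{thm:A}.

The rigid module also controls all products with $L$. For simple modules $L$ and $L'$, let $\dd(L,L')$ be the R-matrix invariant of~\cite{KKKO}, and let $Z(L')$ be the irreducible component of the variety of modules which corresponds to $L'$.

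\begin{thmIntro}[Theorem~\ref{thm:ext}]\label{thm:B}
Let $L$ and $X$ be as in Theorem~\ref{thm:A}, and let $L'$ be any simple module. Then $\dd(L,L')=\dim\Ext^1(X,Y)$ for generic $Y\in Z(L')$. In particular, $L\circ L'$ is simple if and only if $\Ext^1(X,Y)=0$.
\end{thmIntro}

In type $A$, the last statement is the irreducibility criterion proposed in~\cite{LM20}, in the case where one factor is $\square$-irreducible.

Both results rest on a theorem about generic modules which does not involve mutation. Let $\rho_g$ be the generic cluster character with $g$-vector $g$, and write $\Newt(f)$ for the Newton polytope of a Laurent polynomial $f$.

\begin{thmIntro}[Theorem~\ref{thm:VI}]\label{thm:C}
Consider a quiver with potential whose Jacobian algebra is finite-dimensional, with an extended exchange matrix of full rank. For any finite linear combination of generic cluster characters,
\[
\Newt\Big(\sum_g c_g\rho_g\Big)=\operatorname{conv}\bigcup_{c_g\neq0}\Newt(\rho_g).
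\]
\end{thmIntro}

This property is called \emph{valuative independence}. Cheung--Magee--Mandel--Muller~\cite{CMMM} proved it for theta functions. It follows that on every open positroid variety the generic basis and the theta basis have the same Newton polytopes (Corollary~\ref{cor:theta}). Newton polytopes of generic modules were studied by Fei~\cite{Fei}.

To prove Theorem~\ref{thm:C}, we show that if two generic modules have the same extreme vertex in some direction, then they still do after that direction crosses a wall. The reason is that the passage to the next vertex is recorded by a top Chern class on a framed moduli space, and this class depends only on the common vertex. Chern classes were used to count subrepresentations of general quiver representations by Crawley-Boevey~\cite{CB}, and the framed spaces are those of Engel--Reineke~\cite{ER}. To deduce Theorem~\ref{thm:A}, we use Hamiltonian flows to show that $\Newt(b_L)$ contains the Newton polytope of no other function, up to scalars, when $L$ is real. A self-extension of $X$ would provide such a function.

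\begin{exIntro}
For the Kronecker quiver $1\rightrightarrows2$, the generic module with $g=(-1,1)$ has dimension vector $(1,1)$. Its quotients have dimension vectors $(0,0)$, $(1,0)$ and $(1,1)$, and
\[
\rho_g=x_1^{-1}x_2+x_1^{-1}x_2^{-1}+x_1x_2^{-1}.
\]
The module is not rigid. Correspondingly, the triangle $\Newt(\rho_g)$ contains the origin, which is the Newton polytope of the function $1$. By Theorem~\ref{thm:C}, the same is true of every linear combination of generic characters in which $\rho_g$ occurs. This is the kind of containment which Proposition~\ref{prop:min} excludes for real elements.
\end{exIntro}

The paper is arranged as follows. Section~\ref{sec:bg} recalls Jacobian algebras, stability and generic characters. In Section~\ref{sec:vertex}, we show that a generic module is determined by its vertex in any given direction. Section~\ref{sec:newt} deduces Theorem~\ref{thm:C} and applies it to positroids. Finally, Section~\ref{sec:real} proves Theorems~\ref{thm:A} and~\ref{thm:B}.

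\section{Jacobian Algebra Background}\label{sec:bg}

We work over $\C$. Let $Q$ be a finite quiver with a potential $W$ whose completed Jacobian algebra $A$ is finite-dimensional. An $A$-module $R$ has a linear map $R_\alpha:R_i\to R_j$ for each arrow $\alpha:i\to j$, and the projective module $P_i$ satisfies $\Hom(P_i,R)=R_i$. We write $\hom$ and $\ext$ for the dimensions of $\Hom_A$ and $\Ext^1_A$, and $D$ for the linear dual. The variety of $A$-module structures on $\C^v=\bigoplus_i\C^{v_i}$ is $\Rep(v)$. The exchange matrix $B$ has entries $b_{ij}=\#\{i\to j\}-\#\{j\to i\}$.

\subsection{The Standard Complex}

For modules $U$ and $R$ there is a complex $C(U,R)$, in degrees $0$ to $3$:
\[
\bigoplus_i\Hom(U_i,R_i)\xrightarrow{d^0}\bigoplus_{\alpha:i\to j}\Hom(U_i,R_j)\xrightarrow{d^1}\bigoplus_{\alpha:i\to j}\Hom(U_j,R_i)\xrightarrow{d^2}\bigoplus_i\Hom(U_i,R_i).
\]
Here $d^0(\phi)_\alpha=R_\alpha\phi_i-\phi_jU_\alpha$. The map $d^1$ sends $\xi$ to the off-diagonal blocks of the cyclic derivatives of $W$, evaluated on the matrices $\left(\begin{smallmatrix}R_\alpha&\xi_\alpha\\0&U_\alpha\end{smallmatrix}\right)$. The map $d^2$ is the transpose of $d^0$ for the pair $(R,U)$. The complex depends algebraically on $U$ and $R$, and up to signs it is dual to $C(R,U)$. Its cohomology groups are $\Hom(U,R)$, $\Ext^1(U,R)$, $D\Ext^1(R,U)$ and $D\Hom(R,U)$; see~\cite[Theorem 7.6]{JS}. If $u=\dimv U$ and $r=\dimv R$, it follows that
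\begin{equation}\label{eq:euler}
\hom(U,R)-\ext(U,R)+\ext(R,U)-\hom(R,U)=r\cdot Bu.
\end{equation}

Let $p:P^1\to P^0$ be a map of projective modules with cokernel $M$. Its \emph{weight} is $g=[P^1]-[P^0]\in\Z^{Q_0}$. Let $E_p(R)$ be the cokernel of $p^*:\Hom(P^0,R)\to\Hom(P^1,R)$, and let $e_p(R)$ be its dimension. The functor $E_p$ is right exact, $\Ext^1(M,R)$ is a subspace of $E_p(R)$, and
\begin{equation}\label{eq:weight}
g\cdot\dimv R=e_p(R)-\hom(M,R).
\end{equation}
The long exact sequence for $\Hom(-,R)$ gives the following.

\begin{lemma}\label{lem:inj}
Let $F=M/N$ and suppose that $\Hom(N,R)=0$. Then $\Hom(F,R)=\Hom(M,R)$, and the natural map $\Ext^1(F,R)\to E_p(R)$ is injective.
\end{lemma}

\subsection{Stability}\label{ssec:stab}

Let $\theta\in\R^{Q_0}$ and write $\theta(R)=\theta\cdot\dimv R$. A module $R$ is \emph{$\theta$-semistable} if $\theta(R)=0$ and $\theta\leq0$ on its submodules. The $\theta$-semistable modules are closed under kernels, images and cokernels.

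The submodules $N\subseteq M$ which minimize $\theta(M/N)$ are closed under sums and intersections. Hence, among the quotients of $M$ which minimize $\theta$, there is a largest one $F=M/N$ and a smallest one $F'$. Each is the only quotient of $M$ with its dimension vector. Put
\[
H=\ker(F\to F').
\]
Then $H$ is $\theta$-semistable, $\theta$ is positive on the nonzero quotients of $N$, and $\theta$ is negative on the nonzero submodules of $F'$. Consequently, for every $\theta$-semistable module $R$,
\begin{equation}\label{eq:homs}
\Hom(N,F')=0,\qquad\Hom(N,R)=0,\qquad\Hom(R,F)=\Hom(R,H).
\end{equation}

\subsection{Generic Characters}

For $g\in\Z^{Q_0}$, let $P^1=\bigoplus P_i^{\max(g_i,0)}$ and $P^0=\bigoplus P_i^{\max(-g_i,0)}$. Write $\Gr^q(M)$ for the variety of quotients of $M$ with dimension vector $q$. There is a dense open subset of $\Hom(P^1,P^0)$ on which neither the set of $q$ with $\Gr^q(\operatorname{coker}p)\neq\emptyset$ nor the Euler characteristics of these varieties vary. We call its elements \emph{generic}, and we write $M_g$ for the cokernel of any one of them.

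Now let $I\supseteq Q_0$ be a finite set whose additional elements are frozen vertices. Let $\tB$ be an integer $I\times Q_0$ matrix of rank $|Q_0|$ which extends $B$. For $g\in\Z^I$, we define $M_g$ using the restriction of $g$ to $Q_0$, and we use this restriction in dot products with dimension vectors. The \emph{generic character} with $g$-vector $g$ is~\cite{Pla}
\[
\rho_g=\sum_q\chi\big(\Gr^q(M_g)\big)\,x^{g+\tB q}\in\C[x_i^{\pm1}:i\in I].
\]
Each vertex of the convex hull of the exponents $g+\tB q$ with $\Gr^q(M_g)\neq\emptyset$ comes from a unique quotient, by Section~\ref{ssec:stab}. It therefore has coefficient $1$, so this convex hull is $\Newt(\rho_g)$. The same holds with $M_g$ replaced by any module.

A Laurent polynomial is \emph{$g$-pointed} if it is $x^g$ plus a linear combination of monomials $x^{g+\tB q}$ with $0\neq q\in\Z_{\geq0}^{Q_0}$. For example, $\rho_g$ is $g$-pointed.

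\section{Vertices of Generic Modules}\label{sec:vertex}

\begin{defn}
For $g\in\Z^{Q_0}$ and $\theta\in\R^{Q_0}$, let $F$ be the largest quotient of $M_g$ which minimizes $\theta$. The \emph{$\theta$-vertex} of $g$ is $\gamma_\theta(g)=g+B\dimv F$.
\end{defn}

\begin{thm}\label{thm:vertex}
For every $\theta\in\R^{Q_0}$, the map $\gamma_\theta:\Z^{Q_0}\to\Z^{Q_0}$ is injective.
\end{thm}

Throughout this section, we fix $\theta$ and $g$. For a generic presentation $p$ of weight $g$, we use the modules $M,N,F,F',H$ of Section~\ref{ssec:stab} and put
\[
a=\dimv F,\qquad a'=\dimv F',\qquad v=\dimv H=a-a',\qquad\gamma=\gamma_\theta(g)=g+Ba.
\]
These vectors do not depend on $p$. We will show that $v$ is determined by $\gamma$.

\subsection{A Dimension Bound}

We first show that $H$ moves in a large family.

\begin{lemma}\label{lem:dim}
There is a generic presentation $p$ such that the local dimension of $\Rep(v)$ at $H$ is at least $v\cdot v+\gamma\cdot v$.
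\end{lemma}
\begin{proof}
Let $\mathcal T\subseteq\Rep(a)$ be the variety of module structures on $\C^a=\C^v\oplus\C^{a'}$ for which $\C^v$ is a submodule. Let $G$ be the group of graded automorphisms of $\C^a$ preserving $\C^v$, so that $\dim G=v\cdot v+a'\cdot a$. Consider
\[
\mathcal J=\{(p,R,\pi)\ :\ p\in\Hom(P^1,P^0),\ R\in\mathcal T,\ \pi:P^0\to R\text{ surjective},\ \pi p=0\}.
\]
The pairs $(R,\pi)$ form an open subset of a vector bundle over $\mathcal T$ with fiber $\Hom(P^0,R)$. Over this open subset, $\mathcal J$ is a vector bundle with fiber $\Hom(P^1,\ker\pi)$. So the local dimension of $\mathcal J$ at $(p,R,\pi)$ is
\[
\dim_R\mathcal T+\hom(P^1,P^0)-g\cdot a.
\]
By the uniqueness of $F$ and $F'$, the fiber of $\mathcal J$ over a generic $p$ is a single free $G$-orbit. Hence some irreducible component of $\mathcal J$ dominates $\Hom(P^1,P^0)$ and has dimension $\hom(P^1,P^0)+\dim G$. Choose a point of it lying over a generic $p$. At this point $R=F$, the submodule $\C^v$ is $H$, and
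\[
\dim_F\mathcal T\geq v\cdot v+a'\cdot a+g\cdot a.
\]

Now consider the restriction map $\mathcal T\to\Rep(v)$. A tangent vector at $F$ to its fiber is a first-order deformation of $F$ which vanishes on $H$, so it is a $1$-cocycle of $C(F',F)$. These cocycles form a space of dimension $a'\cdot a-\hom(F',F)+\ext(F',F)$. Therefore
\[
\dim_H\Rep(v)\geq v\cdot v+g\cdot a-\big(\ext(F',F)-\hom(F',F)\big).
\]
By~\eqref{eq:euler},
\[
\ext(F',F)-\hom(F',F)=\ext(F,F')-\hom(F,F')-a\cdot Ba'.
\]
Since $\Hom(N,F')=0$, Lemma~\ref{lem:inj} and~\eqref{eq:weight} give $\ext(F,F')-\hom(F,F')\leq g\cdot a'$. Since $B$ is skew-symmetric, $a\cdot Ba'=-a'\cdot Ba=v\cdot Ba$. Combining these, we obtain
\[
\dim_H\Rep(v)\geq v\cdot v+g\cdot(a-a')+v\cdot Ba=v\cdot v+\gamma\cdot v.\qedhere
\]
\end{proof}

\subsection{A Vector Bundle}

Next, we realize $\Hom(R,H)$ as the kernel of a map of vector bundles, as $R$ varies among semistable modules.

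\begin{lemma}\label{lem:bundle}
Let $\mathcal R=(\mathcal R_i)$ be a family of $\theta$-semistable modules over a variety $\mathcal M$. There is a vector bundle $\mathcal K$ on $\mathcal M$ and a map
\[
\delta:\bigoplus_i\mathcal Hom(\mathcal R_i,F_i)\to\mathcal K
\]
whose kernel on the fiber at each module $R$ is $\Hom_A(R,F)$. In the Grothendieck group of vector bundles on $\mathcal M$, we have $[\mathcal K]=\sum_i(a_i+\gamma_i)[\mathcal R_i^*]$.
\end{lemma}
\begin{proof}
The module $F$ has the projective presentation
\[
\bigoplus_{\alpha:i\to j}P_j\otimes F_i\to\bigoplus_iP_i\otimes F_i\to F\to0,
\]
and applying $\Hom(-,R)$ to its first map gives the differential $d^0$ of $C=C(F,R)$. Lift the surjection $M\to F$ to a map from $p$ to this presentation. We obtain a map of complexes from $C$ to $[\Hom(P^0,R)\to\Hom(P^1,R)]$, where the latter is placed in degrees $0$ and $1$. Its shifted cone is a complex
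\[
C^0\to C^1\oplus\Hom(P^0,R)\to C^2\oplus\Hom(P^1,R)\to C^3,
\]
whose last map is $(d^2,0)$. Call it $E^0\to E^1\to E^2\to E^3$. There is an exact sequence
\[
0\to H^0(E)\to\Hom(F,R)\to\Hom(M,R)\to H^1(E)\to\Ext^1(F,R)\to E_p(R).
\]
If $R$ is $\theta$-semistable, then $H^0(E)=H^1(E)=0$ by~\eqref{eq:homs} and Lemma~\ref{lem:inj}.

As $R$ varies, the spaces $E^j$ form a complex of vector bundles on $\mathcal M$, which is exact on every fiber at $E^0$ and $E^1$. So the cokernel of $E^1\to E^2$ is a vector bundle. Let $\mathcal K$ be its dual, and let $\delta$ be the transpose of the induced map $\mathcal K^*\to E^3$. On each fiber, this induced map has cokernel $H^3(C)=D\Hom(R,F)$, which gives the kernel of $\delta$. Finally,
\[
[\mathcal K^*]=[C^0]+\big([C^2]-[C^1]\big)+\big([\Hom(P^1,\mathcal R)]-[\Hom(P^0,\mathcal R)]\big)=\sum_i\big(a_i+(Ba)_i+g_i\big)[\mathcal R_i].\qedhere
\]
\end{proof}

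\subsection{Crossing a Wall}

Let $\tilde g$ be a second weight, and mark the objects associated to it with a tilde.

\begin{prop}\label{prop:edge}
If $\gamma_\theta(g)=\gamma_\theta(\tilde g)$, then $v=\tilde v$.
\end{prop}
\begin{proof}
By symmetry, it is enough to show that $\widetilde H$ has a submodule of dimension vector $v$. We may suppose that $v\neq0$. Choose $p$ as in Lemma~\ref{lem:dim}, and choose any generic $\tilde p$.

Consider triples $(R,\phi,\tilde\phi)$, where $R\in\Rep(v)$ is $\theta$-semistable and $\phi:R\to F$ and $\tilde\phi:R\to\widetilde F$ are maps of graded vector spaces. We require that no nonzero submodule $R'\subseteq R$ with $\theta(R')=0$ be annihilated by both $\phi$ and $\tilde\phi$. We claim that these triples have a projective fine moduli space $\mathcal M$.

To see this, replace $\theta$ by a rational vector with the same sign on every dimension vector between $0$ and $v$. Add to $Q$ a vertex $\infty$ and $a_i+\tilde a_i$ arrows from each $i$ to $\infty$, with no new relations. The resulting algebra is finite-dimensional, and a triple is a module over it of dimension vector $(v,1)$. Write $|u|=\sum_iu_i$. For small rational $\epsilon>0$, take the weight
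\[
(u,c)\mapsto\theta\cdot u+\epsilon(|u|-c|v|).
\]
A module of dimension vector $(v,1)$ is semistable for this weight if and only if it is stable, if and only if it is one of our triples. The claim now follows from~\cite[Propositions 4.3 and 5.3]{King}. The variety of triples is a principal $GL_v$-bundle over $\mathcal M$, which carries a tautological family $(\mathcal R,\phi,\tilde\phi)$.

Lemma~\ref{lem:bundle} gives two vector bundles with sections:
\begin{align*}
\mathcal V&=\mathcal K\oplus\bigoplus_i\mathcal Hom(\mathcal R_i,\widetilde F_i),& s&=(\delta\phi,\tilde\phi),\\
\widetilde{\mathcal V}&=\widetilde{\mathcal K}\oplus\bigoplus_i\mathcal Hom(\mathcal R_i,F_i),&\tilde s&=(\tilde\delta\tilde\phi,\phi).
\end{align*}
Because $\gamma=\tilde\gamma$, both bundles have class $\sum_i(a_i+\tilde a_i+\gamma_i)[\mathcal R_i^*]$. So they have the same rank $r=(a+\tilde a+\gamma)\cdot v$ and the same Chern classes.

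At a zero of $s$, we have $\tilde\phi=0$ and $\phi$ is a homomorphism. Its image lies in $H$ by~\eqref{eq:homs}. Its kernel is then $\theta$-semistable, and hence zero by our requirement on triples. Thus the zeros of $s$ correspond to the submodules of $H$ with dimension vector $v$. Likewise, the zeros of $\tilde s$ correspond to the submodules of $\widetilde H$ with dimension vector $v$.

In particular, $s$ vanishes at exactly one point. By Lemma~\ref{lem:dim}, the local dimension of $\mathcal M$ at this point is
\[
\dim_H\Rep(v)+(a+\tilde a)\cdot v-v\cdot v\geq r.
\]
Let $\mathcal M_0$ be an irreducible component through this point of dimension at least $r$. The point is cut out by $r$ equations, so $\dim\mathcal M_0=r$. By~\cite[Proposition 14.1]{Ful}, the class $c_r(\mathcal V)\cap[\mathcal M_0]$ is a positive multiple of a point. As $\mathcal M_0$ is projective, we get
\[
\deg\big(c_r(\widetilde{\mathcal V})\cap[\mathcal M_0]\big)=\deg\big(c_r(\mathcal V)\cap[\mathcal M_0]\big)>0.
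\]
Hence $\tilde s$ has a zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vertex}]
Suppose that $\gamma_\theta(g)=\gamma_\theta(\tilde g)$, and put $\theta_t=\theta+t(1,\dots,1)$. As $t$ increases, the vector $\gamma_{\theta_t}(g)$ changes only finitely many times. At $t=t_0$ and for $t$ slightly smaller, it is computed from the largest quotient minimizing $\theta_{t_0}$. For $t$ slightly larger, it is computed from the smallest one. So it changes by $-Bv$, where $v$ is taken with respect to $\theta_{t_0}$. The same holds for $\tilde g$. By Proposition~\ref{prop:edge}, the equality $\gamma_{\theta_t}(g)=\gamma_{\theta_t}(\tilde g)$ persists for all $t\geq0$. For large $t$ the only minimizing quotient is zero, and the equality reads $g=\tilde g$.
\end{proof}

\section{Newton Polytopes}\label{sec:newt}

\subsection{Valuative Independence}

Call a linear functional $\nu$ on $\R^I$ \emph{generic} if it is injective on $\Z^I$.

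\begin{thm}\label{thm:VI}
If $f=\sum_gc_g\rho_g$ is a finite sum, then $\Newt(f)$ is the convex hull of the polytopes $\Newt(\rho_g)$ with $c_g\neq0$.
\end{thm}
\begin{proof}
Let $\nu$ be generic and define $\theta$ by $\theta\cdot q=\nu(\tB q)$. The $\nu$-lowest exponent of $\rho_g$ is $g+\tB\dimv F$, where $F$ is the quotient of $M_g$ minimizing $\theta$. Suppose that $\rho_g$ and $\rho_{\tilde g}$ have the same lowest exponent. By Theorem~\ref{thm:vertex}, $g$ and $\tilde g$ agree on $Q_0$. Then $\dimv F=\dimv\widetilde F$, and so $g=\tilde g$.

The lowest terms of the summands of $f$ are therefore distinct. Hence the minimum of $\nu$ on $\Newt(f)$ equals its minimum on the union of the polytopes $\Newt(\rho_g)$ with $c_g\neq0$. Generic functionals are dense, so the result follows.
\end{proof}

\begin{cor}\label{cor:pointed}
If $f$ is $g$-pointed and lies in the span of the generic characters, then $\Newt(\rho_g)\subseteq\Newt(f)$.
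\end{cor}
\begin{proof}
Choose a generic $\nu$ which is positive on the columns of $\tB$. The lowest exponent of $\rho_h$ is $h$, and that of $f$ is $g$. So $\rho_g$ occurs in $f$, and Theorem~\ref{thm:VI} applies.
\end{proof}

\subsection{Positroid Varieties}

Suppose that $W$ is nondegenerate and that $Q$ has a green-to-red sequence. Then the generic characters $\rho_g$ and the theta functions $\vartheta_g$ both form bases of the upper cluster algebra with inverted frozen variables~\cite{Qin24,GHKK}. Both $\rho_g$ and $\vartheta_g$ are $g$-pointed.

\begin{cor}\label{cor:theta}
Under these hypotheses, $\Newt(\rho_g)=\Newt(\vartheta_g)$ for all $g$. This holds in particular for the coordinate ring of any open positroid variety, in the seed of any consistent dimer model.
\end{cor}
\begin{proof}
Corollary~\ref{cor:pointed} gives $\Newt(\rho_g)\subseteq\Newt(\vartheta_g)$. Theta functions are valuatively independent~\cite{CMMM}, so the same argument gives the other inclusion.

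For a positroid, the coordinate ring is the upper cluster algebra by~\cite{GL,MS}, and a green-to-red sequence is constructed in~\cite{FS}. The seed extends to a seed of the Grassmannian~\cite{OPS}. Thus $\tB$ has full rank, and $(Q,W)$ is a restriction of a Grassmannian quiver with potential. The latter is rigid with a finite-dimensional Jacobian algebra~\cite{CZ}. Both properties pass to restrictions, and rigid potentials are nondegenerate~\cite{DWZ}.
\end{proof}

\section{Real Simple Modules}\label{sec:real}

\subsection{The Two Categorifications}\label{ssec:two}

Fix an element $w$ of the Weyl group of a symmetric Kac--Moody algebra. We regard $\mathcal A=\C[N(w)]$ as a ring of Laurent polynomials in its standard initial seed.

We begin with the additive side~\cite{GLS11,GLS12}. The category $\mathcal C_w$ is an extension-closed Frobenius category of modules over the preprojective algebra, and its stable category is $2$-Calabi--Yau. The initial seed comes from a cluster-tilting module $T$, whose stable endomorphism algebra is a finite-dimensional Jacobian algebra $A$~\cite{BIRS}. Each $X\in\mathcal C_w$ has a resolution $0\to T_1\to T_0\to X\to0$ in $\operatorname{add}T$. This gives the index $g(X)=[T_0]-[T_1]\in\Z^I$. It also gives a presentation of the $A$-module $M_X=D\Ext^1(T,X)$, whose weight is the restriction of $g(X)$ to $Q_0$. We write $e_X$ for the function $e_p$ of this presentation. We use the following facts.
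\begin{enumerate}
\item[(A1)] The cluster character is $\varphi_X=\sum_q\chi(\Gr^q(M_X))\,x^{g(X)+\tB q}\in\mathcal A$~\cite{FK,GLS12}.
\item[(A2)] Let $Z$ range over the irreducible components of the varieties of modules in $\mathcal C_w$. The generic values $\varphi_Z$ form a basis of $\mathcal A$, and $\varphi_Z=\rho_{g(Z)}$, where $g(Z)$ is the generic index~\cite{GLS12,Pla}.
\item[(A3)] For an exact sequence $0\to X\to E\to Y\to0$, we have $g(E)=g(X)+g(Y)+\tB r$, where $r$ is the dimension vector of the image of $\Hom(T,Y)\to\Ext^1(T,X)$~\cite{Palu,FK}.
\item[(A4)] We have $\dim\Ext^1(X,Y)=e_X(M_Y)+e_Y(M_X)$. Moreover, $M_X$ has an injective copresentation $0\to M_X\to J^0\to J^1$ such that $[J^1]-[J^0]$ is the restriction to $Q_0$ of $g^-(X):=g(X)+\tB\dimv M_X$~\cite{Palu,Pla}.
\end{enumerate}

We turn to the monoidal side. The simple modules below belong to the category of quiver Hecke algebra modules attached to $w$ in~\cite{KKKO}, and are taken up to grading shift. Their classes $b_L$ form a basis of $\mathcal A$, and $x_i$ is the class of a real simple module $S_i$. Two simple modules \emph{commute} if their product is simple. Write $\Lambda(L,S)$ for the degree of the R-matrix, so that $2\dd(L,S)=\Lambda(L,S)+\Lambda(S,L)$.
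\begin{enumerate}
\item[(M1)] If $L$ is real, then so are its powers $L^n$. For any simple $S$, the products $L\circ S$ and $S\circ L$ have simple heads $L\hd S$ and $S\hd L$, each of which occurs once as a composition factor. The maps $S\mapsto L\hd S$ and $S\mapsto S\hd L$ are injective~\cite{KKKO15,KKKO}.
\item[(M2)] Let $L$ be real. Then $\dd(L,S)$ is a nonnegative integer, which vanishes exactly when $L$ and $S$ commute, and $\Lambda$ is additive under taking powers of $L$. Every composition factor $S'$ of $L\circ S$ satisfies $\Lambda(L,S')\leq\Lambda(L,S)$, with equality exactly for $S'=L\hd S$. It also satisfies $\Lambda(S',L)\leq\Lambda(S,L)$, with equality exactly for $S'=S\hd L$. If $\dd(L,S)>0$, then $\dd(L,S')<\dd(L,S)$~\cite[Sections 3.2 and 4.1]{KKKO}.
\item[(M3)] Each $b_L$ has nonnegative coefficients and is $g(L)$-pointed, for distinct vectors $g(L)$. One of $L\hd S_i$ and $S_i\hd L$ has $g$-vector $g(L)+\varepsilon_i$, where $\varepsilon_i$ is the standard basis vector~\cite{KK}. (Both ends of $b_L$ are treated there, so this holds for either sign convention for $\tB$.)
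\item[(M4)] The semiclassical limit of the quantum cluster structure of~\cite{KKKO} is a Poisson bracket $\{x^m,x^{m'}\}=\omega(m,m')x^{m+m'}$, where $\omega$ is a real skew-symmetric form. We scale it so that $\omega(m,\tB q)=m\cdot q$. If $L$ is real and commutes with $S$, then $\{b_L,b_S\}=\pm\frac12\Lambda(L,S)\,b_Lb_S$, with a sign independent of $L$ and $S$.
\end{enumerate}

The vectors $g(L)$ and the vectors $g(Z)$ form the same set, since both are the lowest exponents of the nonzero elements of $\mathcal A$ for a suitable generic functional. Let $Z(L)$ be the component with $g(Z(L))=g(L)$. This is the usual matching of the two bases through the crystal $B(\infty)$; see~\cite{FO}.

\subsection{Hamiltonian Flows}

For a real simple module $L$, define a derivation $D_L=b_L^{-1}\{b_L,-\}$ of the field of rational functions. It annihilates $b_L$.

\begin{lemma}\label{lem:eigen}
For each $f\in\mathcal A$ and all large $n$, the function $b_L^nf$ is a linear combination of classes of simple modules commuting with $L$. Hence $f$ is a finite sum of eigenvectors of $D_L$ with real eigenvalues.
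\end{lemma}
\begin{proof}
By (M2), multiplication by $b_L$ lowers the largest value of $\dd(L,-)$ on the basis elements which occur, until this value is zero. Now apply (M4).
\end{proof}

We next produce many real modules commuting with $L$. The proof that they are real is known; compare~\cite{LM18,KKOP}.

\begin{lemma}\label{lem:complete}
Let $L$ be real and let $i\in Q_0$. For large $n$, there is a real simple module $L_i$ which commutes with $L$ and has $g(L_i)=ng(L)+\varepsilon_i$.
\end{lemma}
\begin{proof}
By (M3), one of $L^n\hd S_i$ and $S_i\hd L^n$ has this $g$-vector. Call it $L_i$. It commutes with $L$ for large $n$, by Lemma~\ref{lem:eigen}. Suppose that $L_i=L^n\hd S_i$; the other case is symmetric. There are surjections
\[
L^{2n}\circ S_i^2\twoheadrightarrow L^n\circ L_i\circ S_i\cong L_i\circ L^n\circ S_i\twoheadrightarrow L_i\circ L_i.
\]
By (M1), the module $L_i\circ L_i$ then has a simple head which occurs once as a composition factor. It is also self-dual up to shift, so its socle is isomorphic to its head. Hence it is simple.
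\end{proof}

\begin{prop}\label{prop:min}
Let $L$ be real and let $f\in\mathcal A$. If $\Newt(f)\subseteq\Newt(b_L)$, then $f$ is a scalar multiple of $b_L$.
\end{prop}
\begin{proof}
Put $g=g(L)$. After subtracting a multiple of $b_L$, we may assume that $x^g$ does not occur in $f$. Suppose that $f\neq0$. Since $b_L$ has nonnegative coefficients, the ratio $f/b_L$ is bounded on $\R_{>0}^I$.

Let $K$ be any real simple module commuting with $L$. In logarithmic coordinates on $\R_{>0}^I$, the derivation $D_K$ is a bounded smooth vector field, because $b_K$ has nonnegative coefficients. So its flow is defined for all times $t\in\R$. The function $b_L$ is an eigenvector of $D_K$, say with eigenvalue $\lambda$. By Lemma~\ref{lem:eigen}, the restriction of $f/b_L$ to a trajectory is a finite sum $\sum_jc_je^{\lambda_jt}$ with real $\lambda_j$. Such a function is bounded on $\R$ only if it is constant. Thus $D_K(f/b_L)=0$, and we have
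\[
\{b_K,b_L\}=\lambda\,b_Kb_L,\qquad\{b_K,f\}=\lambda\,b_Kf.
\]

Choose a generic functional which is positive on the columns of $\tB$, and let $m$ be the lowest exponent of $f$. Comparing lowest terms in these two equations gives $\omega(g(K),g)=\lambda=\omega(g(K),m)$. Since $m\in\Newt(b_L)$, we may write $m=g+\tB y$ with $y\in\R^{Q_0}$. Then $g(K)\cdot y=0$. Taking $K=L$, and then $K=L_i$ as in Lemma~\ref{lem:complete}, we find that $y_i=0$ for every $i\in Q_0$. So $m=g$, a contradiction.
\end{proof}

\subsection{Rigidity}

\begin{thm}\label{thm:rigid}
Let $L$ be a real simple module. Then $b_L=\varphi_{Z(L)}$, and the generic module $X$ of $Z(L)$ is rigid.
\end{thm}
\begin{proof}
By (A2), (M3) and Corollary~\ref{cor:pointed}, we have $\Newt(\varphi_{Z(L)})\subseteq\Newt(b_L)$. Proposition~\ref{prop:min} then shows that $b_L=\varphi_{Z(L)}=\varphi_X$.

Consider a self-extension $0\to X\to E\to X\to0$, and let $r$ be as in (A3). The quotients of $M_E$ are dual to the submodules $U$ of $\Ext^1(T,E)$. Let $U'$ and $U''$ be the preimage and the image of $U$ under the two maps in
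\[
\Ext^1(T,X)\to\Ext^1(T,E)\to\Ext^1(T,X).
\]
Then $\dimv U'+\dimv U''=\dimv U+r$, so (A3) gives
\[
g(E)+\tB\dimv U=\big(g(X)+\tB\dimv U'\big)+\big(g(X)+\tB\dimv U''\big).
\]
Hence $\Newt(\varphi_E)\subseteq2\Newt(\varphi_X)=\Newt(b_{L^2})$. Proposition~\ref{prop:min}, applied to the real module $L^2$, shows that $\varphi_E$ is a multiple of $\varphi_X^2$. In particular $g(E)=2g(X)$, and so $r=0$.

We have shown that, in the stable category, every morphism $X\to X[1]$ vanishes on morphisms from $T$. It therefore factors through the last map $c$ of the triangle $T_1\to T_0\to X\xrightarrow{c}T_1[1]$. Take two such morphisms $\xi=\alpha c$ and $\eta=\beta c$. Then
\[
\eta[1]\circ\xi=\beta[1]\circ(c[1]\circ\alpha)\circ c=0,
\]
because $c[1]\circ\alpha$ lies in $\Ext^1(T_1,T_1)=0$. So the $2$-Calabi--Yau pairing on $\Ext^1(X,X)$ vanishes. This pairing is nondegenerate, and we conclude that $\Ext^1(X,X)=0$.
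\end{proof}

\subsection{Products with a Real Module}

\begin{thm}\label{thm:ext}
Let $L$ be real, with rigid module $X$, and let $L'$ be simple. Then $\dd(L,L')=\dim\Ext^1(X,Y)$ for generic $Y\in Z(L')$.
\end{thm}
\begin{proof}
For nonzero $f\in\mathcal A$, let $\Sigma(f)$ be the smallest interval containing the eigenvalues of $D_L$ which occur in $f$. We compute this interval in two ways.

First, let $S$ be simple and let $n$ be large. By (M2) and (M4), the extreme eigenvalues in $b_L^nb_S$ come from $L^n\hd S$ and $S\hd L^n$. They are $\pm\frac12\Lambda(L,S)$ and $\mp\frac12\Lambda(S,L)$, so $\Sigma(b_S)$ has length $\dd(L,S)$. By the injectivity in (M1), the extreme terms coming from different $S$ cannot cancel. Hence $\Sigma(f)\supseteq\Sigma(b_S)$ whenever $b_S$ occurs in $f$. In particular, $\Sigma(\varphi_Y)\supseteq\Sigma(b_{L'})$.

Second, put $g=g(X)$ and $g^-=g^-(X)$. We claim that, for every module $M$,
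\begin{equation}\label{eq:max}
\max_{M\twoheadrightarrow F}g\cdot\dimv F=e_X(M),\qquad\max_{N\subseteq M}g^-\cdot\dimv N=g^-\cdot\dimv M+\hom(M,M_X).
\end{equation}
In the first equation, the inequality $\leq$ follows from~\eqref{eq:weight} and right exactness. Since $X$ is rigid, $e_X$ vanishes on $M_X$ by (A4), and hence on the category $\Fac M_X$ of quotients of its powers. So $\Fac M_X$ is a torsion class, and equality holds for the torsion-free quotient of $M$.

The second equation is dual. By (A4), the function $R\mapsto g^-\cdot\dimv R+\hom(R,M_X)$ is the dimension of the cokernel of $\Hom(R,J^0)\to\Hom(R,J^1)$. It vanishes at $M_X$, because $g^-\cdot\dimv M_X=g\cdot\dimv M_X$. These vanishing statements also show that $g\cdot\dimv F<0$ for every nonzero quotient $F$ of $M_X$, and that $g^-\cdot\dimv N<0$ for every nonzero submodule $N$ of $M_X$.

It follows that $x^g$ is the only term of $b_L=\varphi_X$ which maximizes $\omega(g,-)$. Grade the Laurent polynomials by this functional. If $u$ has top homogeneous part $u_0$ of degree $\lambda$, then $\{b_L,u\}$ has degree at most $\lambda$, and its part of degree $\lambda$ is $\lambda x^gu_0$. So a Laurent polynomial which is an eigenvector of $D_L$ has top degree equal to its eigenvalue. Similarly, $x^{g^-}$ is the only term of $b_L$ which minimizes $\omega(g^-,-)$, and the eigenvalue is also the bottom degree for this second grading. Applying this to the eigenvectors in $b_L^nf$, we obtain
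\begin{equation}\label{eq:interval}
\Sigma(f)=\Big[\min_{m\in\Newt(f)}\omega(g^-,m),\ \max_{m\in\Newt(f)}\omega(g,m)\Big].
\end{equation}
Since $\Newt(\varphi_Y)\subseteq\Newt(b_{L'})$ by Corollary~\ref{cor:pointed}, this gives $\Sigma(\varphi_Y)\subseteq\Sigma(b_{L'})$. The two intervals are therefore equal, and have length $\dd(L,L')$.

It remains to evaluate~\eqref{eq:interval} for $f=\varphi_Y$. Put $h=g(Y)$. By~\eqref{eq:max}, the right endpoint is $\omega(g,h)+e_X(M_Y)$. The exponents of $\varphi_Y$ can be written as $h+\tB\dimv M_Y-\tB\dimv N$ with $N\subseteq M_Y$. So by~\eqref{eq:max} and~\eqref{eq:weight}, the left endpoint is
\[
\omega(g^-,h)-\hom(M_Y,M_X)=\omega(g,h)-h\cdot\dimv M_X-\hom(M_Y,M_X)=\omega(g,h)-e_Y(M_X).
\]
The length is $e_X(M_Y)+e_Y(M_X)$, which is $\dim\Ext^1(X,Y)$ by (A4).
\end{proof}

\subsection{Consequences}

The characters of reachable rigid modules are the cluster monomials~\cite{GLS11}, and these are real~\cite{KKKO}. Theorem~\ref{thm:rigid} therefore gives the following.

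\begin{cor}
If every rigid module in $\mathcal C_w$ is reachable, then the real elements of the dual canonical basis of $\C[N(w)]$ are exactly the cluster monomials.
\end{cor}

We next return to the circle algebra $C$ of the Grassmannian $\Gr(k,n)$.

\begin{cor}
If $b$ and $b^2$ both belong to the dual canonical basis of the homogeneous coordinate ring of $\Gr(k,n)$, then $b$ is the cluster character of a rigid Cohen--Macaulay $C$-module.
\end{cor}
\begin{proof}
Setting one frozen Pl\"ucker coordinate equal to $1$ gives a ring $\C[N(w)]$. This map is injective in each degree, and it takes dual canonical basis elements to dual canonical basis elements. By Theorem~\ref{thm:rigid}, the image of $b$ is $\varphi_X$ for a rigid module $X\in\mathcal C_w$. By~\cite{JKS}, the module $X$ lifts to a rigid Cohen--Macaulay $C$-module whose character is the homogenization of $\varphi_X$ of least degree. Adding copies of the projective module of the chosen frozen coordinate gives a rigid module with character $b$.
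\end{proof}

Finally, consider the irreducible representations $Z(\mathfrak m)$ of general linear groups over a non-archimedean local field, where $\mathfrak m$ is a multisegment supported on one cuspidal line. Under parabolic induction, they multiply as the dual canonical basis in type $A$. The multisegment $\mathfrak m$ also labels an irreducible component $C_{\mathfrak m}$ of a variety of modules over the preprojective algebra, and a module has an open orbit exactly when it is rigid; see~\cite{LM18,LM20}. Theorems~\ref{thm:rigid} and~\ref{thm:ext}, with $w$ the longest element, now read as follows.

\begin{cor}
Suppose that $Z(\mathfrak m)\times Z(\mathfrak m)$ is irreducible. Then $C_{\mathfrak m}$ contains the open orbit of a module $X$. For any multisegment $\mathfrak n$ on the same line, $Z(\mathfrak m)\times Z(\mathfrak n)$ is irreducible if and only if $\Ext^1(X,Y)=0$ for generic $Y\in C_{\mathfrak n}$.
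\end{cor}

\end{document}
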